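\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\He}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\mb}{\medskip\noindent}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[De Giorgi's theorem for a sub-Laplacian structure]{From finite perimeter to smoothness: De Giorgi's theorem on manifolds with a sub-Laplacian structure}
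\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q05, 35H20, 35B65, 53C17}

\begin{abstract}
We prove that a perimeter minimizer on an equiregular sub-Riemannian manifold is smooth wherever its excess is small, provided that the directions orthogonal to its normal generate all brackets of length two. In Carnot groups this condition is also necessary. It follows that minimal boundaries in contact manifolds of dimension at least five, and isoperimetric sets in the Heisenberg groups $\He^k$, $k\geq2$, are smooth outside a closed set of zero perimeter measure. The proof rests on a linearization theorem for sets, which needs no a priori regularity.
\end{abstract}

\maketitle

\tableofcontents

Paralinearization, due to Bony \cite{Bo}, turns a nonlinear equation into a linear one with a smoother remainder. Bernicot and Sire \cite{BS} brought this method to manifolds with a sub-Laplacian $-\sum X_i^2$, in order to study the regularity of solutions of nonlinear equations in the derivatives $X_iu$. Their geometric hypotheses were weakened in \cite{BCF}, and Street \cite{St} proved smoothness for fully nonlinear maximally subelliptic equations. These regularity results are conditional: the derivatives entering the nonlinearity must be H\"older continuous from the start. Variational problems provide much less, and the main difficulty is to reach this threshold.

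The model case is the minimal surface equation, whose natural solutions are sets of finite perimeter. In $\R^n$, De Giorgi \cite{DG} showed that a minimizer is smooth wherever its normal is almost constant in quadratic mean. The analogous statement for a sub-Laplacian structure is a basic problem of the subject, going back to the existence and structure theory of \cite{GN,FSSC}. To our knowledge it has remained open even in the Heisenberg groups $\He^k$, $k\geq 2$.

There, Capogna, Citti and Manfredini \cite{CCM} proved smoothness for Euclidean Lipschitz graphs obtained by vanishing viscosity. For general minimizers, the first steps of De Giorgi's program are known: Lipschitz approximation \cite{Mo1,MS} and a height bound \cite{MV}. The former was extended in \cite{PSV} to a class of groups of step two, called plentiful. Monti \cite{Mo2} obtained a harmonic approximation, under a stronger notion of minimality. The decay of the excess was missing.

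We prove the full theorem, in any step and without a group structure. Let $X_1,\dots,X_m$ be an equiregular H\"ormander frame, of homogeneous dimension $Q$, spanning a distribution $\D$. Let $\D^2=\D+[\D,\D]$. For a unit vector $\nu\in\R^m$, we call $(x,\nu)$ \emph{nondegenerate} if
\begin{equation}\label{eq:nd}
\D_x+\operatorname{span}\{[a\cdot X,b\cdot X]_x:\ a,b\perp\nu\}=\D^2_x .
\end{equation}
Plentiful groups are the groups of step two in which this always holds. We write $P_E$ and $\nu_E$ for the horizontal perimeter measure and normal of a set $E$. The $(H,\Lambda)$-minimizers below are defined in Section \ref{sec:pre}. They include perimeter minimizers ($H=\Lambda=0$) and isoperimetric sets in Carnot groups.

\begin{thm}\label{thm:main}
Let $(x_0,\nu_0)$ be nondegenerate, $H\in C^\infty(M)$ and $\Lambda\geq0$. There is $\eps_0>0$ with the following property. If $r\leq\eps_0$, if $E$ is an $(H,\Lambda)$-minimizer in $B(x_0,r)$, and if
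\[
r^{1-Q}\int_{B(x_0,r)}|\nu_E-\nu_0|^2\,dP_E\leq\eps_0,
\]
then $\partial E\cap B(x_0,r/2)$ is a $C^\infty$ hypersurface without characteristic points.
\end{thm}

\begin{cor}\label{cor:ae}
If every pair $(x,\nu)$ is nondegenerate, the boundary of an $(H,\Lambda)$-minimizer is a $C^\infty$ hypersurface outside a relatively closed set of zero $(Q-1)$-dimensional Hausdorff measure. This applies to all sub-Riemannian contact manifolds of dimension at least $5$, and to isoperimetric sets in $\He^k$, $k\geq2$.
\end{cor}

Condition \eqref{eq:nd} cannot be weakened.

\begin{thm}\label{thm:sharp}
Let $\nu$ be a degenerate direction of a Carnot group. There are a point $x_0$ and a perimeter minimizer $E$ near $x_0\in\partial E$ such that $\nu_E$ is continuous and $\nu_E(x_0)=\nu$, while $\partial E$ is nowhere of class $C^1$.
\end{thm}

Thus a Carnot group satisfies the conclusion of Corollary \ref{cor:ae} if and only if it has no degenerate direction.

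Let us explain the obstacle. To linearize, one must interpolate between $E$ and a smooth competitor at a cost that is quadratic in their distance. Cutting and pasting has a linear cost. Interpolating between graph functions fails too: the area of an intrinsic graph $\varphi$ in $\He^k$ involves $\partial_y\varphi+\varphi\,\partial_t\varphi$, and $\partial_t\varphi$ is not controlled, so adding a smooth function to $\varphi$ can make the area infinite. Our main new tool, Proposition \ref{prop:glue}, glues two arbitrary sets at quadratic cost. As in a paraproduct, the rough object is frozen separately at each scale. Here it is replaced by a half-space on each ball of a Whitney covering. The construction also works relative to curved foliations. The same argument therefore gives flatness of every order, and neither Lipschitz approximation nor Schauder theory is needed.

The overall scheme of harmonic approximation is De Giorgi's, the gluing plays the role of Luckhaus' lemma \cite{Lu}, and the iteration with polynomials follows Campanato \cite{Ca}. The idea of working on the slices parallel to a vertical hyperplane comes from \cite{MV}.

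\section{Preliminaries: perimeter for a sub-Laplacian structure}\label{sec:pre}

\subsection{The vector fields and their rescalings}

All statements are local. Let $M$ be a manifold of dimension $n$ with a smooth positive measure $\mu$, and let $X=(X_1,\dots,X_m)$, $m\geq2$, be pointwise independent smooth vector fields.

\begin{ass}
For each $j$, the commutators of the $X_i$ of length at most $j$ span a bundle $\D^j$ of constant rank, and $\D^j=TM$ for large $j$.
\end{ass}

Let $d$ be the Carnot--Carath\'eodory distance, with open balls $B(x,r)$. Near $x_0$, complete $X$ to a frame $Z_1,\dots,Z_n$ of commutators adapted to the flag $(\D^j)$. Let $d_j$ be the length of $Z_j$, and $Q=\sum d_j$. For $y\in\R^n$ put
\[
\Phi_x(y)=\exp\Big(\sum y_jZ_j\Big)(x),\qquad \delta_ry=(r^{d_j}y_j)_j,\qquad y'=(y_1,\dots,y_m).
\]
\emph{Rescaling at $(x,r)$} means pulling back $rX$, $r^{-Q}\mu$ and $d/r$ by $\Phi_x\circ\delta_r$. A function $h$ defining a foliation is rescaled to $(h\circ\Phi_x\circ\delta_r-h(x))/r$.

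We use the following classical facts \cite{NSW,Be,Je}. For $y$ in a bounded set, the rescaled fields and density are smooth in $(x,r,y)$ up to $r=0$. At $r=0$ they are the left-invariant generators and a Haar measure of a Carnot group $\G_x$, written in exponential coordinates, whose layers are $V_j=\D^j_x/\D^{j-1}_x$. The rescaled distances converge to that of $\G_x$, locally uniformly in $(x,y)$. Consequently, locally and for small $r$, we have $\mu(B(x,r))\simeq r^Q$, and there are smooth cutoffs equal to $1$ on $B(x,r)$, supported in $B(x,2r)$, with $|X\psi|\lesssim1/r$. Moreover $d(x,y)\lesssim|x-y|^{1/d_n}$ in any chart.

\begin{lem}\label{lem:W}
If $(x,\nu)$ is nondegenerate, the normal subgroup $\W=\{\nu\cdot y'=0\}$ of $\G_x$ is a Carnot group with first layer $\nu^\perp$.
\end{lem}

\begin{proof}
The Lie algebra $\mathfrak w$ generated by $\nu^\perp\subset V_1$ contains $V_2$, hence $[\nu,\nu^\perp]$. So the derivation $\operatorname{ad}\nu$ preserves $\mathfrak w$. Then $\R\nu+\mathfrak w$ is a subalgebra containing $V_1$, and it is the whole Lie algebra.
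\end{proof}

\subsection{Perimeter and minimizers}

For $\phi:M\to\R^m$, let $\dv\phi$ be the $\mu$-divergence of $\phi\cdot X$. A function $u\in L^1_{loc}$ has locally bounded variation if there is an $\R^m$-valued Radon measure $Du$ with $\int\phi\cdot dDu=-\int u\dv\phi\,d\mu$ for all test functions $\phi$. For a set $E$ we write $D\one_E=\nu_EP_E$, with $P_E=|D\one_E|$. The coarea formula $|Du|=\int P_{\{u>s\}}\,ds$ holds \cite{GN}.

\begin{df}
Let $H\in C^\infty(M)$ and $\Lambda\geq0$. A set $E$ of locally finite perimeter in an open set $\Omega$ is an \emph{$(H,\Lambda)$-minimizer} in $\Omega$ if, whenever $U$ is open and $E\sd F\Subset U\Subset\Omega$,
\[
P_E(U)+\int_{E\cap U}H\,d\mu\leq P_F(U)+\int_{F\cap U}H\,d\mu+\Lambda\,\mu(E\sd F)^2 .
\]
\end{df}

Rescaling multiplies perimeters by $r^{1-Q}$ and changes $(H,\Lambda)$ into $(rH,r^{Q+1}\Lambda)$. We let $\partial E$ be the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure.

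By the isoperimetric inequality \cite{GN}, minimizers are quasiminimizers of perimeter in small balls. They therefore satisfy the density estimates of \cite{KKLS}: for $y\in\partial E$, small $\rho$ and $B(y,2\rho)\subset\Omega$,
\begin{equation}\label{eq:dens}
\mu(B(y,\rho)\cap E)\simeq\mu(B(y,\rho)\setminus E)\simeq\rho^Q,\qquad P_E(B(y,\rho))\simeq\rho^{Q-1},
\end{equation}
with locally uniform constants independent of $E$. We take $E$ to be open, with topological boundary $\partial E$. It follows that $\mu(B(y,\rho)\cap E)\gtrsim\rho^Q$ for every $y\in\overline E$, and likewise for the complement.

\subsection{The excess relative to a foliation}

Let $h$ be smooth with $Xh\neq0$, and let $\n=\n_h=Xh/|Xh|$. The \emph{excess} of $u$ is the nonnegative measure
\[
\E_u=\E^h_u=|Du|-\n\cdot Du .
\]
For a set we write $\E_E=\frac12|\nu_E-\n|^2P_E$. The coarea formula gives $\E_u=\int\E_{\{u>s\}}ds$. For open $U$, the number $\E_u(U)$ is the supremum of $\int(\phi-\psi\n)\cdot dDu$ over test functions in $U$ with $|\phi|\leq\psi\leq1$. So it is lower semicontinuous under convergence in distributions.

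If $E$ is a minimizer and $E\sd F\Subset U$, an integration by parts gives
\begin{equation}\label{eq:min}
\E_E(U)\leq\E_F(U)+\sup_U|\dv\n-H|\;\mu(E\sd F)+\Lambda\,\mu(E\sd F)^2 .
\end{equation}

Fix a nondegenerate pair $(x_0,\nu_0)$. Since \eqref{eq:nd} is an open condition, it holds on $K\times\NN$, where $K$ is a small compact neighborhood of $x_0$ and $\NN$ is a compact neighborhood of $\nu_0$ in the unit sphere. Implicit constants may depend on these data and on $(H,\Lambda)$. For a word $I$, let $X_I$ be the corresponding product of the $X_i$.

\begin{df}
A triple $(x,r,h)$ is \emph{$\eta$-regular} if $r\leq\eta^2$, $B(x,r/\eta)\subset K$, and there is $\xi\in\NN$ such that, on this ball,
\[
|Xh-\xi|\leq\eta,\qquad r^{|I|-1}|X_Ih|\leq\eta\quad\text{for }2\leq|I|\leq1/\eta .
\]
\end{df}

This property passes to smaller balls: if $\eta\leq\eta_0/2$, then $(z,\rho,h)$ is $\eta_0$-regular for all $z\in B(x,r/(2\eta))$ and $\rho\leq r$.

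It also gives compactness. If $(x_k,r_k,h_k)$ is $\eta_k$-regular and $\eta_k\to0$, then, along a subsequence, the rescaled fields, densities and functions converge in $C^\infty_{loc}(\R^n)$. The limits are the generators of a group $\G=\G_x$, a Haar measure, and $\ell(y)=\nu\cdot y'$, for some $(x,\nu)\in K\times\NN$. Indeed, the rescaled $Z_j$ are commutators of the rescaled $X_i$ and form a convergent frame, so all derivatives of the rescaled $h_k$ are locally bounded.

In particular, for $\eta_0$ small, every $\eta_0$-regular triple satisfies
\begin{equation}\label{eq:slab}
\mu\big(B(x,r)\cap\{0<\pm(h-h(x))<a\}\big)\gtrsim a\,r^{Q-1},\qquad 0<a\leq r .
\end{equation}
Also, if $\psi$ is the cutoff of $B(x,r)$, then for every set $E$ of locally finite perimeter
\begin{equation}\label{eq:flux}
\int\psi\,\n\cdot dD\one_E=-\int_E\dv(\psi\n)\,d\mu\lesssim r^{Q-1}.
\end{equation}

\section{Examples and counterexamples}

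\subsection{Nondegenerate structures}

A pair $(x,\nu)$ is degenerate exactly when there is a nonzero linear form $\lambda$ on $V_2$ such that the $2$-form $\lambda([\cdot,\cdot])$ on $V_1$ vanishes on $\nu^\perp\times\nu^\perp$. This $2$-form then has rank two. So all directions are nondegenerate if and only if all the nonzero forms $\lambda([\cdot,\cdot])$ have rank at least four.

This is the case for Riemannian manifolds, for contact manifolds of dimension at least $5$ (in particular strictly pseudoconvex CR manifolds of such dimension), for quaternionic contact manifolds, and for all groups of Heisenberg type except $\He^1$. The condition involves only the first two layers and puts no restriction on the step.

\subsection{Isoperimetric sets}

Let $E$ minimize the total perimeter among the subsets of a Carnot group of volume $v\in(0,\infty)$. Put $a=(Q-1)/Q$. By dilation, every set $F$ of finite volume $w$ has perimeter at least $(w/v)^aP_E(\G)$. For all $w\geq0$ we have
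\[
(w/v)^a\geq1+a(w-v)/v-C_v(w-v)^2 .
\]
Hence $E$ is an $(H,\Lambda)$-minimizer with constant $H=-aP_E(\G)/v$ and some $\Lambda$.

\subsection{Degenerate directions}

Minimizers of low regularity in $\He^1$ are well known \cite{Ri}. We lift a Lipschitz version of the graphical strips of \cite{DGNP}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $\lambda$ as above. After multiplying it by a constant, we can choose an orthonormal basis of $V_1$ with $e_1=\nu$ and $\lambda([a,b])=a_1b_2-a_2b_1$. Let $z$ be $\lambda$ applied to the second layer of the exponential coordinates. The Baker--Campbell--Hausdorff formula gives $Xz=\frac12(-y_2,y_1,0,\dots,0)$.

Let $\gamma:\R\to\R$ be $\frac12$-Lipschitz and $C^1$ on no interval, with $\gamma(0)=0$. In $\Omega=\{\frac12<y_2<\frac32\}$ put $E=\{y_1>y_2\gamma(z)\}$. Its boundary is a Lipschitz graph which is nowhere $C^1$. Wherever $\gamma'(z)$ exists,
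\[
X\big(y_1/y_2-\gamma(z)\big)=\big(y_2^{-2}+\tfrac12\gamma'(z)\big)(y_2,-y_1,0,\dots,0),
\]
and the scalar factor is positive. So $\nu_E=\n$, where $\n=(y_2,-y_1,0,\dots,0)/(y_1^2+y_2^2)^{1/2}$. This field is divergence free. Thus, if $E\sd F\Subset U\Subset\Omega$,
\[
P_E(U)=\int_U\n\cdot dD\one_E=\int_U\n\cdot dD\one_F\leq P_F(U).
\]
Take $x_0=(0,1,0,\dots,0)$.
\end{proof}

\section{A Poincar\'e inequality for sets}

The next estimate does not use minimality.

\begin{prop}\label{prop:poinc}
There are $\eta_0\in(0,\frac1{10})$ and $C$ such that, with $L=1/\eta_0$, the following holds. If $(x,r,h)$ is $\eta_0$-regular and $E$ has locally finite perimeter in $B(x,Lr)$, there is $c\in\R$ with
\[
\mu\big((E\sd\{h>c\})\cap B(x,r)\big)^2\leq C\,r^{Q+1}\,\E_E(B(x,Lr)).
\]
\end{prop}

\begin{proof}
If this fails, there are $(1/k)$-regular triples for which it fails with $C=L=k$. Rescale and pass to a convergent subsequence. We show that the inequality holds for large $k$ with a fixed constant and a fixed dilation factor, which is a contradiction.

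We may assume that $\nu=e_1$. On any given bounded region and for large $k$, we can use the coordinates $(s,w)=(h,y_2,\dots,y_n)$. Fix $S>0$ and a Euclidean ball $D\subset\R^{n-1}$ such that the rescaled unit balls lie in $(-S,S)\times D$. The fields
\[
Y_j=X_j-\frac{X_jh}{X_1h}X_1,\qquad 2\leq j\leq m,
\]
are tangent to the slices $\{s=\text{const}\}$ and converge smoothly to the generators of $\W$. Put $u=\one_E$.

\mb{\bf Step 1:} Oscillation along the slices.\\
There is a word such that $\gamma(t)=\exp(t_1X_{j_1})\cdots\exp(t_qX_{j_q})$, with all $j_i\geq2$, reaches every point of $\W$ at a value of $t$ where $\gamma$ is a submersion onto $\W$. Indeed, by Lemma \ref{lem:W} and Chow's theorem, some word is a submersion at some point. Appending the reversed word, we get a submersion at a point sent to the identity. The claim then holds near the identity, and everywhere by dilation.

Let $\Gamma_t$ be the corresponding composition of the flows of the $Y_j$. It converges smoothly to right multiplication by $\gamma(t)$. By the implicit function theorem and compactness, there is a ball $T\subset\R^q$ with the following property. For large $k$ and every $(s,w)\in(-S,S)\times D$, the image of Lebesgue measure on $T$ under $t\mapsto\Gamma_t(s,w)$ dominates a fixed multiple of Lebesgue measure on $\{s\}\times D$.

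All the flow lines involved stay in a fixed ball $U$, and the flows have bounded Jacobians. Recall that $\|u\circ e^{tY}-u\|_{L^1}$ is locally bounded by $C|t|$ times the mass of the measure $Yu$, by Friedrichs' mollification. Therefore
\[
\int_{-S}^S\int_D\int_D|u(s,w)-u(s,w')|\,dw\,dw'\,ds\lesssim\int_T\|u\circ\Gamma_t-u\|_{L^1((-S,S)\times D)}\,dt\lesssim\sum_j|Y_ju|(U).
\]

Let $e=\E_E(2U)$. We may suppose that $e$ is small, since otherwise there is nothing to prove. Then $P_E(U)\lesssim1$, as in \eqref{eq:flux}. The coefficient vector of $Y_j$ is orthogonal to $\n$, so $|Y_ju|\lesssim|\nu_E-\n|P_E$. By the Cauchy--Schwarz inequality, $|Y_ju|(U)\lesssim\sqrt e$.

Fix $0\leq\chi\in C_c^\infty(D)$ with $\int\chi=1$, and put $\bar u(s)=\int u(s,w)\chi(w)\,dw$. We have obtained
\begin{equation}\label{eq:slice}
\int_{-S}^S\int_D|u-\bar u(s)|\,dw\,ds\lesssim\sqrt e .
\end{equation}

\mb{\bf Step 2:} Monotonicity across the slices.\\
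The field $N=|Xh|^{-1}\n\cdot X$ satisfies $Nh=1$. So $N=\partial_s+V$, where $V$ is tangent to the slices and has coefficients bounded in $C^1$. Since $(\n\cdot\nu_E)_-\leq1-\n\cdot\nu_E$, we have $Nu\geq-C\E_E$. In the sense of distributions in $s$,
\[
\bar u'=\int\chi\,Nu\,dw+\int(u-\bar u)\,\dv_w(\chi V)\,dw .
\]
By \eqref{eq:slice}, the negative part of $\bar u'$ has mass $O(\sqrt e)$. Hence $\bar u(s_1)\leq\bar u(s_2)+\frac14$ for almost all $s_1<s_2$.

Let $c$ be the essential infimum of $\{\bar u>\frac12\}$, with $c=S$ if this set is null. Then $\bar u\leq\frac12$ almost everywhere to the left of $c$, and $\bar u\geq\frac14$ to its right. As $u$ takes only the values $0$ and $1$,
\[
|\bar u(s)-\one_{s>c}|\leq4\bar u(s)(1-\bar u(s))=2\int|u-\bar u(s)|\chi\,dw .
\]
With \eqref{eq:slice}, this gives $\|u-\one_{\{h>c\}}\|_{L^1((-S,S)\times D)}\lesssim\sqrt e$.
\end{proof}

We now fix $\eta_0$ so that \eqref{eq:slab} and \eqref{eq:flux} hold as well.

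\section{Gluing two sets at quadratic cost}

Given $x$ and $t>0$, write $A_\delta=\{y:|d(x,y)-t|<\delta\}$.

\begin{prop}\label{prop:glue}
Let $0<\delta<t/4$, and suppose that $(z,\rho,h)$ is $\eta_0$-regular for all $z\in A_{3\delta}$ and $\rho\leq\delta$. Let $E_1,E_2$ have locally finite perimeter. There is a set $F$ of locally finite perimeter, equal to $E_2$ on $B(x,t-\delta)$ and to $E_1$ on $\{d(x,\cdot)>t+\delta\}$, such that $\E_F(A_{2\delta})\leq C\,\mathcal S$, where
\[
\mathcal S=\E_{E_1}(A_{3\delta})+\E_{E_2}(A_{3\delta})+\delta^{-Q-1}\mu\big((E_1\sd E_2)\cap A_{3\delta}\big)^2 .
\]
The constant $C$ is independent of $x,t,\delta,h,E_1,E_2$.
\end{prop}

\begin{proof}
Let $E_0$ be the set equal to $E_2$ in $B(x,t)$ and to $E_1$ elsewhere. We regularize it at a scale which is of order $\delta$ on the interface and tends to zero on both sides.

\mb{\bf Step 1:} The covering.\\
For $0<\rho_0<\delta/(100L)$ put
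\[
\rho(y)=\rho_0+\frac1{100L}\big(\delta-|d(x,y)-t|\big)_+ .
\]
Choose a maximal family of points $z_i\in A_{5\delta/2}$ such that the balls $B(z_i,\rho_i/5)$ are disjoint, where $\rho_i=\rho(z_i)$. It is finite. Put $B_i=B(z_i,\rho_i)$.

Since $\rho$ is $(100L)^{-1}$-Lipschitz, the balls $\frac12B_i$ cover $A_{5\delta/2}$. The balls $20LB_i$ lie in $A_{3\delta}$ and have bounded overlap, and the radii of two intersecting ones have ratio at most $\frac32$. Let $(\varphi_i)$ be a smooth partition of unity on $A_{5\delta/2}$, with $\varphi_i$ supported in $B_i$ and $|X\varphi_i|\lesssim1/\rho_i$.

Choose $c_i\in\R$ minimizing
\[
b_i=\rho_i^{-Q}\mu\big((E_0\sd\{h>c_i\})\cap10B_i\big).
\]
If $10B_i$ misses the sphere $\{d(x,\cdot)=t\}$, then $E_0$ agrees on it with $E_1$ or with $E_2$, and Proposition \ref{prop:poinc} gives $\rho_i^{Q-1}b_i^2\lesssim(\E_{E_1}+\E_{E_2})(10LB_i)$. Otherwise $\rho_i\simeq\delta$. Comparing $E_0$ with $E_1$, we then get the same bound with the additional term $\delta^{-Q-1}\mu((E_1\sd E_2)\cap10B_i)^2$.

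Let $b_i^*=\max\{b_j:B_j\cap2B_i\neq\emptyset\}$. By bounded overlap,
\begin{equation}\label{eq:sum}
\sum_i\rho_i^{Q-1}(b_i^*)^2\lesssim\sum_i\rho_i^{Q-1}b_i^2\lesssim\mathcal S .
\end{equation}

\mb{\bf Step 2:} The good balls.\\
Put $\Theta=\sum_j\varphi_j(h-c_j)$ and $G=\{\Theta>0\}$. Among the balls $B_i$ meeting $A_{2\delta}$, call \emph{good} those with $b_i^*\leq b_0$, for a small constant $b_0$, and \emph{bad} the others.

Let $B_i$ be good, and let $y\in2B_i$ satisfy $\Theta(y)=0$. Then $h(y)$ is a convex combination of the numbers $c_j$ with $y\in B_j$. So for each such $j$ there is $l$, with $y\in B_l$, such that $h(y)$ lies between $c_j$ and $c_l$.

The ball $B(y,\rho_i)$ is contained in $10B_j\cap10B_l$. On it, the sets $\{h>c_j\}$ and $\{h>c_l\}$ both differ from $E_0$, hence from each other, by a set of measure $O(b_i^*\rho_i^Q)$. By \eqref{eq:slab},
\[
\min(|c_j-h(y)|,\rho_i)\lesssim b_i^*\rho_i .
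\]
For small $b_0$ this means that $|c_j-h(y)|\lesssim b_i^*\rho_i$. Consequently
\[
|X\Theta(y)-Xh(y)|=\Big|\sum_j(h(y)-c_j)X\varphi_j(y)\Big|\lesssim b_i^* .
\]
So $G$ has smooth boundary in $2B_i$, with $|\nu_G-\n|\lesssim b_i^*$ and $\n\cdot\nu_G\geq\frac12$. Now \eqref{eq:flux} gives $P_G(B_i)\lesssim\rho_i^{Q-1}$, and therefore
\begin{equation}\label{eq:good}
\E_G(B_i)\lesssim(b_i^*)^2\rho_i^{Q-1}.
\end{equation}

\mb{\bf Step 3:} The bad balls.\\
Let $\psi_i$ be the cutoff of $B_i$. On $A_{2\delta}$ define
\[
\psi=1-\prod_{B_i\text{ bad}}(1-\psi_i),\qquad u_{\rho_0}=\psi+(1-\psi)\one_G .
\]
This function equals $1$ on the bad balls. On the good ones, $\E_{u_{\rho_0}}\leq\E_G+2|X\psi|\mu$. For a bad ball, $\int|X\psi_i|\,d\mu\lesssim\rho_i^{Q-1}\lesssim(b_i^*)^2\rho_i^{Q-1}$. Hence \eqref{eq:sum} and \eqref{eq:good} give $\E_{u_{\rho_0}}(A_{2\delta})\lesssim\mathcal S$, uniformly in $\rho_0$.

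\mb{\bf Step 4:} The limit $\rho_0\to0$.\\
Let $y\in A_{2\delta}\setminus A_\delta$ be a point where $E_0$ has density $1$. The balls which determine $u_{\rho_0}(y)$ have radii comparable to $\rho_0$ and lie within distance $O(\rho_0)$ of $y$. Their numbers $b_j$ tend to $0$, as we see by testing with a very negative $c$. So $\psi(y)=0$ for small $\rho_0$.

Moreover, if $y\in B_j$, the set $\{h>c_j\}$ fills a proportion of $B(y,\rho_0)$ which tends to $1$. By \eqref{eq:slab}, $c_j<h(y)$. Thus $u_{\rho_0}(y)=1$ for small $\rho_0$. In the same way, $u_{\rho_0}(y)=0$ for small $\rho_0$ at points of density $0$.

Let $u$ be a weak-$*$ limit of $u_{\rho_0}$ in $L^\infty$. Then $0\leq u\leq1$, and $u=\one_{E_0}$ almost everywhere on $A_{2\delta}\setminus A_\delta$. The measures $Du_{\rho_0}$ are locally bounded, as in \eqref{eq:flux}. So $u$ has locally bounded variation, and $\E_u(A_{2\delta})\lesssim\mathcal S$ by lower semicontinuity. Extend $u$ by $\one_{E_0}$. By the coarea formula, $F=\{u>s\}$ has the required properties for some $s\in(0,1)$.
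\end{proof}

\section{The linearization theorem}

Put $R=4L$. Consider $\eta_k$-regular triples $(x_k,r_k,h_k)$ with $\eta_k\to0$, and $(H,\Lambda)$-minimizers $E_k$ in $B(x_k,Rr_k)$ with $x_k\in\partial E_k$. Suppose that, for some positive $\eps_k\to0$,
\begin{equation}\label{eq:hyp}
r_k^{1-Q}\E^{h_k}_{E_k}(B(x_k,Rr_k))\leq\eps_k^2,\qquad r_k\sup_{B(x_k,Rr_k)}|\dv\n_{h_k}-H|=o(\eps_k).
\end{equation}

Rescale at $(x_k,r_k)$, keeping the same letters, and pass to a subsequence converging to $(\G,\ell)$, with $\ell=\nu\cdot y'$. Let $\mu_k$ be the rescaled measures and $\n_k=\n_{h_k}$. Denote by $B^k_\rho$ and $B_\rho$ the balls centered at $0$ for the rescaled and the limit distances.

The perimeter measure $\omega$ of $\{\ell>0\}$ is a Haar measure on $\W=\{\ell=0\}$. Let $X'$ be the component of the horizontal gradient of $\G$ in $\nu^\perp$. Let $\Delta=\sum(e_a\cdot X)^2$, where $(e_a)$ is an orthonormal basis of $\nu^\perp$. On $\W$ this operator is hypoelliptic, by Lemma \ref{lem:W} and H\"ormander's theorem \cite{Ho}.

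\begin{thm}\label{thm:lin}
Along a subsequence, there is a smooth function $f$ on $\W\cap B_1$ with $\Delta f=0$ and the following property. If $g_k\to g$ in $C^\infty_{loc}(\R^n)$ and $\rho<1$, then
\[
\limsup_{k\to\infty}\ \eps_k^{-2}\,\E^{h_k-\eps_kg_k}_{E_k}(B^k_\rho)\leq\frac12\int_{\overline{B_\rho}}|X'(f-g)|^2\,d\omega .
\]
\end{thm}

\begin{proof}
Unless otherwise indicated, excesses are relative to $h_k$. Weak limits of measures are taken in $B_4$, along subsequences.

\mb{\bf Step 1:} Three limit measures.\\
By Proposition \ref{prop:poinc} there is $c_k$ with $\mu_k((E_k\sd\{h_k>c_k\})\cap B^k_4)\lesssim\eps_k$. As $0\in\partial E_k$, the density estimates force $c_k\to0$. So $E_k\to\{\ell>0\}$ in measure. The perimeters are bounded, and hence $\n_k\cdot D\one_{E_k}\wto\omega$. By the density estimates again, $E_k$ agrees with $\{h_k>c_k\}$ on any compact subset of $B_4\setminus\W$ for large $k$.

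The measures
\[
\sigma_k=\frac{\E_{E_k}}{\eps_k^2},\qquad
\tau_k=\frac{\nu_{E_k}-(\nu_{E_k}\cdot\n_k)\n_k}{\eps_k}P_{E_k},\qquad
\lambda_k=\frac{\one_{\{h_k>c_k\}}-\one_{E_k}}{\eps_k}\mu_k
\]
are bounded; for $\tau_k$ use the Cauchy--Schwarz inequality. Let $\sigma,\tau,\lambda$ be their limits. They are supported in $\W$, and $\tau$ takes values in $\nu^\perp$.

For $a\perp\nu$ put $a_k=a-(a\cdot\n_k)\n_k$. Since $a_k\cdot D\one_{\{h_k>c_k\}}=0$, every test function $\psi$ satisfies
\[
\int\psi\,a_k\cdot d\tau_k=\int\dv(\psi a_k)\,d\lambda_k .
\]
In the limit, $\tau=-X'\lambda$ as distributions on $\W$.

\mb{\bf Step 2:} Tilting the reference normal.\\
Let $\zeta_k\perp\n_k$ be continuous and converge locally uniformly to $\zeta$. Put $\n_k'=(\n_k-\eps_k\zeta_k)/|\n_k-\eps_k\zeta_k|$. Then
\[
\n_k-\n_k'=\eps_k\zeta_k+\tfrac12\eps_k^2|\zeta_k|^2\n_k+O(\eps_k^3),
\]
and so
\begin{equation}\label{eq:tilt}
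\eps_k^{-2}(1-\n_k'\cdot\nu_{E_k})P_{E_k}\wto\sigma+\zeta\cdot\tau+\tfrac12|\zeta|^2\omega .
\end{equation}
The limit is nonnegative for every continuous $\zeta\perp\nu$. Replacing $\zeta$ by its multiples, we get, for test functions $\psi\geq0$,
\[
\Big|\int\psi\,\zeta\cdot d\tau\Big|^2\leq2\int\psi\,d\sigma\int\psi|\zeta|^2d\omega .
\]
Hence $\tau=-v\,\omega$ with $v\in L^2_{loc}(\omega)$. Letting $\zeta\to v$ gives $\sigma\geq\frac12|v|^2\omega$.

Thus $\lambda$ is a measure on $\W\cap B_4$ whose horizontal derivatives are in $L^2_{loc}$. Mollification and the Poincar\'e inequality on the Carnot group $\W$ show that $\lambda=f\omega$, with $f$ in the horizontal Sobolev space $W^{1,2}_{loc}$. We have
\begin{equation}\label{eq:lsc}
\tau=-X'f\,\omega,\qquad\sigma\geq\tfrac12|X'f|^2\omega .
\end{equation}

\mb{\bf Step 3:} Smooth competitors.\\
Fix $t\in(1,2)$ such that $\partial B_t$ is null for $\sigma+\omega$, and let $\delta<\frac1{10}$. Write $A^k_\delta$ and $A_\delta$ for the annuli centered at $0$, of middle radius $t$, in the rescaled and limit distances. For $g\in C^\infty(\R^n)$ put $E_k'=\{h_k-\eps_kg>c_k\}$. The boundaries of these sets converge smoothly to $\W$, and Taylor's formula gives
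\[
\eps_k^{-2}\E_{E_k'}\wto\tfrac12|X'g|^2\omega,\qquad
\eps_k^{-1}(\one_{E_k}-\one_{E_k'})\mu_k\wto(g-f)\,\omega .
\]
We claim that
\begin{equation}\label{eq:L1}
\limsup_k\ \eps_k^{-1}\mu_k\big((E_k\sd E_k')\cap A^k_{3\delta}\big)\leq\int_{A_{4\delta}}|f-g|\,d\omega .
\end{equation}

For small $a>0$, take a partition of unity $(\psi_i)$ on $A_{7\delta/2}$, independent of $k$. We subordinate it to $O(a^{-Q})$ balls $B^{(i)}$ of radius $a$ whose dilates by $3L$ have bounded overlap and lie in $A_{4\delta}$. On each ball, Proposition \ref{prop:poinc} approximates $E_k$ and $E_k'$ by two superlevel sets of $h_k$. These two sets are nested, so the difference of their indicator functions has constant sign. Therefore, for large $k$,
\[
\int\psi_i|\one_{E_k}-\one_{E_k'}|\,d\mu_k\leq\Big|\int\psi_i(\one_{E_k}-\one_{E_k'})\,d\mu_k\Big|+Ca^{\frac{Q+1}2}\big[(\E_{E_k}+\E_{E_k'})(3LB^{(i)})\big]^{1/2}.
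\]
By the Cauchy--Schwarz inequality, the last terms sum to $O(a^{1/2}\eps_k)$. Letting $k\to\infty$ and then $a\to0$ proves \eqref{eq:L1}.

\mb{\bf Step 4:} Use of minimality.\\
Apply Proposition \ref{prop:glue}, with $E_k$ outside and $E_k'$ inside, and call the result $F_k$. Then $\E_{F_k}(B^k_R)=O(\eps_k^2)$, where the constant may depend on $g$ and $\delta$. By Proposition \ref{prop:poinc}, $F_k$ differs in $B_4^k$ from some $\{h_k>c_k'\}$ by a set of measure $O(\eps_k)$.

Now $F_k=E_k$ in $B^k_4\setminus B^k_3$. This annulus contains a ball of fixed radius centered on $\{h_k=c_k\}$. So \eqref{eq:slab} gives $|c_k-c_k'|=O(\eps_k)$, and hence $\mu_k(E_k\sd F_k)=O(\eps_k)$. By \eqref{eq:hyp}, the two error terms in the rescaled form of \eqref{eq:min} are $o(\eps_k^2)$. It follows that
\[
\E_{E_k}(B^k_{t+2\delta})\leq\E_{E_k'}(B^k_{t-\delta})+\E_{F_k}(A^k_{2\delta})+o(\eps_k^2).
\]
Divide by $\eps_k^2$, and use Proposition \ref{prop:glue} and \eqref{eq:L1}. We obtain
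\[
\sigma(B_t)\leq\frac12\int_{B_t}|X'g|^2d\omega+C\big(\sigma+|X'g|^2\omega\big)(A_{4\delta})+C\delta^{-Q-1}\Big(\int_{A_{4\delta}}|f-g|\,d\omega\Big)^2,
\]
with $C$ independent of $g$ and $\delta$.

Let $\psi\in C_c^\infty(\W\cap B_t)$, and take $\delta$ so small that $\psi=0$ on $A_{4\delta}$. By mollification, we can let $g\to f+\psi$ in $W^{1,2}(\W\cap B_3)$. The last term then disappears. Letting $\delta\to0$ removes the middle one, and leaves
\[
\sigma(B_t)\leq\frac12\int_{B_t}|X'(f+\psi)|^2d\omega .
\]
Together with \eqref{eq:lsc}, this shows that $\sigma=\frac12|X'f|^2\omega$ on $B_t$ and that $f$ minimizes the Dirichlet integral. So $\Delta f=0$ and $f$ is smooth.

Finally, the unit normal of $h_k-\eps_kg_k$ has the form $\n_k'$ of Step 2, with $\zeta=X'g$. The limit in \eqref{eq:tilt} is then $\frac12|X'(f-g)|^2\omega$ on $B_t$. This proves the theorem.
\end{proof}

\section{Propagation of flatness to small scales, and smoothness}

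\subsection{Formal solutions}

Give $y_j$ the weight $d_j$; all degrees below are weighted. Fix $N\geq1$. Let $\PP_N$ be the space of polynomials of degree at most $N$ which vanish at $0$. Write $h=\sum_{j=1}^Nh_{(j)}$ for the decomposition into homogeneous parts, and put
\[
\|h\|_r=\max_j\,r^{j-1}\|h_{(j)}\|,
\]
where $\|\cdot\|$ is the largest modulus of a coefficient. This is the size of $h$ after rescaling by $r$. Through $\Phi_x$, we regard $h$ as a function near $x$.

We say that $h\in\PP_N$ is \emph{$N$-minimal at $x$} if $h_{(1)}=\xi\cdot y'$ with $|\xi|=1$, and if the Taylor series of $\dv\n_h-H$ at $x$, in these coordinates, has no term of degree at most $N-2$. The second condition is empty for $N=1$.

For $p\in\PP_N$, let $T_{x,r}(p)$ be the Taylor polynomial of degree $N-2$ of $\dv\n_p-rH$, computed in the structure rescaled at $(x,r)$. It is smooth in $(x,r,p)$, up to $r=0$, as long as $p_{(1)}\neq0$. The second condition above says that $T_{x,r}$ vanishes at the rescaling of $h$. It is unchanged when $h$ is multiplied by a positive constant.

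\begin{lem}\label{lem:onto}
Let $(x,\nu)\in K\times\NN$ and $\ell=\nu\cdot y'$. Then $T_{x,0}(\ell)=0$, and the differential of $T_{x,0}$ at $\ell$ is $\Delta$. It maps $\PP_N$ onto the polynomials of degree at most $N-2$.
\end{lem}

\begin{proof}
The normal $\n_\ell$ is constant, and the derivative of $\n_p$ at $\ell$ in the direction $g$ is $X'g$. This gives the first two assertions.

Write the points of $\G_x$ as $\exp(s\nu)w$, with $w\in\W$. This change of variables preserves polynomials and their degrees, and $\Delta$ acts on $w$ alone. It is therefore enough to solve $\Delta p=q$ on $\W$ for a homogeneous polynomial $q$. By the Lax--Milgram lemma and hypoellipticity, there is a smooth solution near the identity. Its homogeneous Taylor component of degree $\deg q+2$ is a polynomial solution.
\end{proof}

The implicit function theorem and compactness give the following consequence. If $r$ is small and $p$ is close to some $\nu\cdot y'$ with $\nu\in\NN$, then
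\begin{equation}\label{eq:ift}
T_{x,r}\ \text{ has a zero within distance }C\|T_{x,r}(p)\|\text{ of }p .
\end{equation}

\subsection{Improvement of flatness}

Put $\gamma=N-\frac12$ and $\beta=N-\frac14$. Let $K'$ be a compact neighborhood of $x_0$ in the interior of $K$. Let $E$ be an $(H,\Lambda)$-minimizer in $B(x,Rr)$, with $x\in\partial E\cap K'$. We say that $(x,r,h)$ is \emph{$\eps$-flat} if $h$ is $N$-minimal at $x$ and, with $s=\eps^{1/\beta}$,
\[
r\leq s,\qquad r^{j-1}\|h_{(j)}\|\leq s^{j-1}\quad(2\leq j\leq N),\qquad r^{1-Q}\E^h_E(B(x,Rr))\leq\eps^2 .
\]

\begin{prop}\label{prop:imp}
There are $\eps_N,\theta_N>0$, independent of $E$, with the following property. Let $(x,r,h)$ be $\eps$-flat, with $\eps\leq\eps_N$ and $Xh(x)\in\NN$. Then there are $\theta\in[\theta_N,\frac12]$ and $h'$ such that $(x,\theta r,h')$ is $\theta^\gamma\eps$-flat and $\|h'-h\|_r\leq\eps/\theta_N$.
\end{prop}

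\begin{proof}
Otherwise, there are counterexamples $(E_k,x_k,r_k,h_k,\eps_k)$ to the statement with $\eps_N=\theta_N=1/k$. Put $s_k=\eps_k^{1/\beta}$. The rescalings $p_k$ of $h_k$ approach linear functions and $r_k\to0$. So these triples are $\eta_k$-regular for some $\eta_k\to0$.

We check the second condition in \eqref{eq:hyp}. Rescale at the larger radius $\tilde r_k=ar_k/s_k\leq a$, where $a$ is a small fixed number. The nonlinear coefficients of $h_k$ are then at most $a$. So $\tilde r_k(\dv\n_{h_k}-H)$ is bounded, with all its derivatives, on the rescaled unit ball. It has no Taylor term of degree at most $N-2$. Hence, on $B(x_k,Rr_k)$,
\[
r_k|\dv\n_{h_k}-H|\lesssim(r_k/\tilde r_k)^N\lesssim s_k^N=o(\eps_k).
\]

Let $f$ be given by Theorem \ref{thm:lin}. Let $g$ be the Taylor polynomial of degree $N$ of $f-f(0)$ on $\W$, extended by $g(\exp(s\nu)w)=g(w)$. Then $g\in\PP_N$ and $\Delta g=0$. Moreover $|X'(f-g)|\leq C_f\rho^N$ on $\W\cap\overline{B_\rho}$ for small $\rho$.

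Since $T_{x_k,r_k}(p_k)=0$, Lemma \ref{lem:onto} gives $T_{x_k,r_k}(p_k-\eps_kg)=o(\eps_k)$. By \eqref{eq:ift}, there are $g_k\to g$ in $\PP_N$ with $T_{x_k,r_k}(p_k-\eps_kg_k)=0$. Undo the rescaling and divide by the length of the linear part, which is $1+O(\eps_k)$. This produces an $N$-minimal polynomial $h_k'$ with $\|h_k'-h_k\|_{r_k}=O(\eps_k)$.

For each small fixed $\theta$, Theorem \ref{thm:lin} gives
\[
\limsup_k\ \eps_k^{-2}(\theta r_k)^{1-Q}\E^{h_k'}_{E_k}(B(x_k,R\theta r_k))\leq C_f'\,\theta^{2N}.
\]
Fix $\theta\leq\frac12$ so small that $C_f'\theta^{2N}<\theta^{2\gamma}$ and $\theta^{1-\gamma/\beta}\leq\frac12$. For $2\leq j\leq N$ we have $\eps_k=o(s_k^{j-1})$, because $\beta>N-1$. So, for large $k$,
\[
(\theta r_k)^{j-1}\|(h_k')_{(j)}\|\leq2(\theta s_k)^{j-1}\leq(\theta^{\gamma/\beta}s_k)^{j-1}.
\]
Also $\theta r_k\leq\theta^{\gamma/\beta}s_k$. Thus $(x_k,\theta r_k,h_k')$ is $\theta^\gamma\eps_k$-flat for large $k$, a contradiction.
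\end{proof}

Let $\NN'$ be a compact neighborhood of $\nu_0$ in the interior of $\NN$.

\begin{cor}\label{cor:decay}
Let $(x,r_0,h)$ be $\eps$-flat, with $Xh(x)\in\NN'$ and $\eps$ small enough, depending on $N$. Then there is $h_x\in\PP_N$ with $Xh_x(x)\in\NN$, $\|h_x-h\|_{r_0}\leq C_N\eps$ and
\begin{equation}\label{eq:decay}
\rho^{1-Q}\E^{h_x}_E(B(x,\rho))\leq C_N\,\eps^2(\rho/r_0)^{2\gamma},\qquad0<\rho\leq r_0 .
\end{equation}
\end{cor}

\begin{proof}
Iterate Proposition \ref{prop:imp}. We get radii $r_i$ with $\theta_N\leq r_{i+1}/r_i\leq\frac12$, and $\eps^{(i)}$-flat triples $(x,r_i,h^i)$, where $\eps^{(i)}=\eps(r_i/r_0)^\gamma$. The linear parts move by $O(\eps)$ in total, so they remain in $\NN$ and the iteration never stops. For $l\geq i$,
\[
\|h^{l+1}-h^l\|_{r_i}\leq\theta_N^{-1}\eps^{(l)}(r_i/r_l)^{N-1}=\theta_N^{-1}\eps^{(i)}(r_l/r_i)^{1/2}.
\]
So $h^i$ converges to some $h_x$, with $\|h_x-h^i\|_{r_i}\lesssim\eps^{(i)}$. Hence $|\n_{h_x}-\n_{h^i}|\lesssim\eps^{(i)}$ on $B(x,r_i)$. With \eqref{eq:dens}, this gives \eqref{eq:decay} for $\rho=r_i$, and then for all $\rho$.
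\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\Sigma=\partial E\cap B(x_0,r/2)$. For small $\eps_0$, this set lies in $K'$.

\mb{\bf Step 1:} First order.\\
Take $N=1$, $x\in\Sigma$, $r_0=r/(4R)$ and $h=\nu_0\cdot y'$. On $B(x,Rr_0)$ we have $|\n_h-\nu_0|\lesssim r$. So $(x,r_0,h)$ is $C\eps_0^{1/2}$-flat. Fix $\eps_0$ small. Corollary \ref{cor:decay} then gives unit vectors $\xi_x$, in a fixed compact subset of the interior of $\NN'$, such that
\begin{equation}\label{eq:first}
\lim_{\rho\to0}\ \sup_{x\in\Sigma}\ \rho^{1-Q}\int_{B(x,\rho)}|\nu_E-\xi_x|^2dP_E=0 .
\end{equation}
The number $\eps_0$ will not be changed again.

\mb{\bf Step 2:} All orders.\\
Let $N$ be arbitrary, and fix $\eps$ admissible in Corollary \ref{cor:decay}. We have $T_{x,\rho}(\xi_x\cdot y')=O(\rho)$. By \eqref{eq:ift} and a normalization, there is an $N$-minimal $h$ with $\|h-\xi_x\cdot y'\|_\rho\lesssim\rho$. In particular $|\n_h-\xi_x|\lesssim\rho$ on $B(x,R\rho)$.

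By \eqref{eq:first}, there is a radius $\rho_N>0$, independent of $x\in\Sigma$, at which this triple is $\eps$-flat and $Xh(x)\in\NN'$. Corollary \ref{cor:decay} now provides a bounded family $(h_x)_{x\in\Sigma}$ in $\PP_N$, with $Xh_x(x)\in\NN$, such that
\[
\E_E^{h_x}(B(x,\rho))\leq C\rho^{Q-1+2\gamma}
\]
for small $\rho$. From now on, constants may depend on $N$ and $r$, but not on $x$.

\mb{\bf Step 3:} Pointwise estimates.\\
For small $\rho$, the triple $(x,\rho,h_x)$ is $\eta_0$-regular. Proposition \ref{prop:poinc} gives $c_\rho$ with
\[
\mu\big((E\sd\{h_x>c_\rho\})\cap B(x,\rho)\big)\leq C\rho^{Q+\gamma}.
\]
Put $a=A\rho^{1+\gamma/Q}$, with $A$ a large constant; then $a<\rho$ for small $\rho$. If $y\in B(x,\rho/2)$ and $h_x(y)\geq c_\rho+a$, the ball $B(y,a/2)$ lies in $\{h_x>c_\rho\}\cap B(x,\rho)$. The density estimate for $E^c$ then forces $y\in E$. Similarly, $h_x(y)\leq c_\rho-a$ implies $y\notin\overline E$. Taking $y=x$ shows that $|c_\rho|<a$.

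Now choose $\rho=3d(x,y)$, and recall that $d(x,y)\lesssim|x-y|^{1/d_n}$ in a fixed chart. Given an integer $l\geq2$, take $N$ so large that $1+\gamma/Q\geq l\,d_n$. For $y$ in a neighborhood of $x$ of uniform size, we obtain
\begin{equation}\label{eq:trap}
h_x(y)>C|x-y|^l\ \Longrightarrow\ y\in E,\qquad h_x(y)<-C|x-y|^l\ \Longrightarrow\ y\notin\overline E .
\end{equation}

\mb{\bf Step 4:} Smoothness.\\
The functions $h_x$ are bounded in $C^l$, vanish at $x$, and satisfy $|dh_x(x)|\gtrsim1$. So \eqref{eq:trap} with $l=2$ gives interior and exterior tangent Euclidean balls, of uniform radius, at every point of $\Sigma$. Hence $\Sigma$ is locally the graph of a $C^{1,1}$ function $\varphi$.

For any $l$, the hypersurface $\{h_x=0\}$ is tangent to $\Sigma$ at $x$. It is thus a graph in the same coordinates, with uniform $C^l$ bounds. By \eqref{eq:trap}, $\varphi$ agrees at every point with a polynomial up to an error of order $l$, with uniform constants. The converse of Taylor's theorem \cite{Ca} gives $\varphi\in C^{l-1}$. As $l$ is arbitrary, $\Sigma$ is smooth. Finally, $T_x\Sigma=\ker dh_x(x)$ and $Xh_x(x)\neq0$, so no point of $\Sigma$ is characteristic.
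\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
By \eqref{eq:dens}, the measure $P_E$ is locally doubling on $\partial E$, and it is locally comparable there to the $(Q-1)$-dimensional Hausdorff measure. By Lebesgue's differentiation theorem, $P_E$-almost every $x$ satisfies $|\nu_E(x)|=1$ and
\[
r^{1-Q}\int_{B(x,r)}|\nu_E-\nu_E(x)|^2dP_E\to0\qquad\text{as }r\to0.
\]
Theorem \ref{thm:main} applies at each such point. The set of points near which $\partial E$ is a smooth noncharacteristic hypersurface is therefore relatively open and of full measure. The two particular cases were verified in Section 2.
\end{proof}

\begin{rem}
We obtain no bound on the Hausdorff dimension of the singular set beyond Corollary \ref{cor:ae}. In particular, the corollary gives smoothness almost everywhere of isoperimetric sets in $\He^k$, $k\geq 2$, but it does not identify them with the spheres conjectured by Pansu.
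\end{rem}

\end{document}
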